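\documentclass[reqno]{amsart}
\usepackage{mathrsfs,amsmath,amssymb,cite}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\A{\mathscr{A}}
\def\D{\mathscr{D}}
\def\E{\mathscr{E}}
\def\HH{\mathscr{H}}
\def\P{\mathscr{P}}
\def\Sw{\mathscr{S}}
\def\d{\mathrm{d}}
\def\Cset{\mathbb{C}}
\def\Rset{\mathbb{R}}
\def\Tset{\mathbb{T}}
\def\Zset{\mathbb{Z}}
\def\epsilon{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Nonintegrability for fixed parameter values]
{Poincar\'e's nonintegrability theorem for fixed values of the small parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Poincar\'e's nonintegrability theorem and its modern versions exclude only first integrals that depend analytically or meromorphically on the small parameter. We remove this requirement for twist Hamiltonian systems with one and a half or two degrees of freedom. If the Poincar\'e set has an accumulation point and contains one nondegenerate resonance, then for every small nonzero value of the parameter there is no real-analytic first integral, except possibly in a doubly degenerate situation: the integral would have a level surface of multiplicity at least three, and the system would have an isolated parabolic periodic orbit. In particular, there is no analytic Morse--Bott integral. More precisely, outside this situation integrability forces the resonances to lie in a generalized arithmetic progression. The proof uses no estimate of the splitting of separatrices. We apply the result to the periodically forced Duffing oscillator, and show that it fails if the twist condition is replaced by Poincar\'e's Hessian condition.
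\end{abstract}
\maketitle

\section{Introduction}

We study the existence of first integrals for Hamiltonian systems
\begin{equation}
\dot\theta=H_I,\quad \dot I=-H_\theta,\qquad
H=H_0(I)+\epsilon H_1(I,\theta,t;\epsilon),\quad (I,\theta,t)\in U\times\Tset^2,
\label{eqn:sys}
\end{equation}
when the small parameter $\epsilon\neq0$ is \emph{fixed}. Here $U\subset\Rset$ is an open interval, $\Tset=\Rset/2\pi\Zset$, and $H$ is real-analytic in all its arguments. Time-periodic Hamiltonian perturbations of single-degree-of-freedom systems take this form in action-angle variables, and so do nearly integrable systems with two degrees of freedom on an energy level. A \emph{first integral} always means a nonconstant real-analytic function on $U\times\Tset^2$ which is constant along orbits.

Poincar\'e \cite{P92} proved that if sufficiently many resonant tori break at first order in $\epsilon$, then there is no first integral \emph{depending analytically on $\epsilon$}. See \cite{AKN06,K96,MI94} for later accounts and variants. Yagasaki \cite{Y21} obtained a related obstruction, near a single resonant periodic orbit, to meromorphic integrability in the sense of Bogoyavlenskij \cite{B98}, and applied it to the forced Duffing oscillator. Real-analytic obstructions were given by Motonaga and Yagasaki \cite{MY21}, and recently in \cite{GM26,ZMEV26}. All these results concern integrals that are analytic or meromorphic in $\epsilon$ near $\epsilon=0$. They do not say that any single system of the family is nonintegrable.

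For a fixed $\epsilon$, real-analytic nonintegrability is usually deduced from a transverse homoclinic orbit \cite{M73}. In \eqref{eqn:sys} the separatrices are created by the perturbation and their splitting is exponentially small. It has been computed for special classes of perturbations (see \cite{BFGS12} and its references), and genericity theorems are known \cite{Z73}, but Poincar\'e's hypotheses give no lower bound for it. We show that these hypotheses, with one nondegenerate resonance, nevertheless obstruct integrability for \emph{every} small $\epsilon\neq0$. Only the following situation escapes our argument.

\begin{dfn}
\label{dfn:exc}
A first integral $F$ of \eqref{eqn:sys} is \emph{exceptional} if both of the following hold:
\begin{enumerate}
\item[(i)] all first and second derivatives of $F$ vanish on a two-dimensional surface;
\item[(ii)] some iterate of the Poincar\'e map has an isolated fixed point whose two multipliers equal one.
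\end{enumerate}
\end{dfn}

Morse--Bott integrals, which form the standard class in the topological theory of integrable systems \cite{BF04}, are not exceptional. Neither is an integral whose critical orbits are isolated, however degenerate they are. If the isolated periodic orbits are nondegenerate, no integral is exceptional. We put no lower bound on the width of the complex domain of $F$.

The idea of the proof is as follows. An analytic first integral takes the same values on the two sides of a chain of islands. When this symmetry is continued away from the islands, it matches every resonance with its second neighbor. We then continue the action variable around the separatrix into the islands, and find that two matched resonances must have comparable sizes. A resonance of width of order $\sqrt{|\epsilon|}$ therefore cannot be matched with a nearby one, which has high order and is much thinner. So the resonances stay a definite distance apart as $\epsilon\to0$, contrary to Poincar\'e's hypothesis.

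Several ingredients have predecessors. The singularities of actions at a separatrix are classical invariants of integrable systems \cite{BF04,DMT94}. Invariant curves with complex rotation numbers were studied in \cite{CMS14}. Our use of holomorphic curves that approach the real phase space is in the spirit of LeBrun and Mason \cite{LM02}, and the identity \eqref{eqn:mono} is a form of the monotonicity argument of Lasry and Lions \cite{LL07}. We also use the uniform version, due to Fontich and Sim\'o \cite{FS90}, of Moser's normal form \cite{M56}.

The main results are stated in Section~2. Section~3 describes the real phase portrait of an integrable system \eqref{eqn:sys}, and Section~4 carries out the continuation into the islands. The proofs are completed in Section~5. We treat the Duffing oscillator in Section~6 and give further examples in Section~7.

\section{Main Results}

Let $\omega=H_0'$. We call $I\in U$ \emph{resonant} if $\omega(I)=n/l$ with relatively prime integers $n$ and $l>0$, and then define the potential
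\[
V_I(\phi)=\frac1{2\pi l}\int_0^{2\pi l}H_1(I,\phi+\omega(I)t,t;0)\,\d t .
\]
Up to normalization, $V_I'$ is the subharmonic Melnikov function. The \emph{Poincar\'e set} $\P$ consists of the resonant $I$ for which $V_I$ is not constant. We assume the following.
\begin{enumerate}
\item[\bf(A1)] $\omega'(I)\neq0$ for all $I\in U$.
\item[\bf(A2)] There is $I_0\in\P$ such that $V_{I_0}''\neq0$ wherever $V_{I_0}$ attains its maximum or minimum.
\end{enumerate}
Thus (A2) holds if one subharmonic Melnikov function has only simple zeros. Poincar\'e's hypothesis is that $\P$ is a key set for $C^\omega(U)$, which means that it has an accumulation point in $U$.

\begin{thm}
\label{thm:main}
Suppose that {\rm(A1)} and {\rm(A2)} hold and that $\P$ has an accumulation point in $U$. Then there is $\epsilon_0>0$ such that, for each $\epsilon$ with $0<|\epsilon|<\epsilon_0$, the system \eqref{eqn:sys} has no nonexceptional first integral.
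\end{thm}

This follows from a rigidity theorem which also applies to finite Poincar\'e sets.

\begin{dfn}
A \emph{chain} is a finite or infinite increasing sequence $(I_j)$ in $U$, with at least two terms, such that any three consecutive terms satisfy
\begin{equation}
H_0(I_{j+1})-H_0(I_{j-1})=\omega(I_j)(I_{j+1}-I_{j-1}),
\label{eqn:chain}
\end{equation}
and which cannot be prolonged in $U$ in either direction.
\end{dfn}

Under (A1) a chain is determined by two consecutive terms. For $H_0=I^2/2$ the chains are the arithmetic progressions. A chain has no accumulation point in $U$. Indeed, near such a point \eqref{eqn:chain} would give $d_j/d_{j-1}=1+O(d_j+d_{j-1})$ for the steps $d_j=I_{j+1}-I_j$. Since the steps are summable, they could not tend to zero.

\begin{thm}
\label{thm:chain}
Suppose that {\rm(A1)} and {\rm(A2)} hold and that $\P\neq\{I_0\}$. If \eqref{eqn:sys} has a nonexceptional first integral for each of a sequence of nonzero values of $\epsilon$ tending to zero, then $\P$ is contained in a chain $(I_j)$ with zeroth term $I_0$. Moreover, the terms $I_{\pm2}$ belong to $\P$ whenever they exist.
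\end{thm}

For an analytic Hamiltonian $\HH=\HH_0(I_1,I_2)+\epsilon\HH_1(I_1,I_2,\theta_1,\theta_2;\epsilon)$ with frequencies $\omega_i=\partial\HH_0/\partial I_i$, the potentials are the averages of $\HH_1|_{\epsilon=0}$ over the unperturbed periodic orbits.

\begin{cor}
\label{cor:2dof}
Let $\Gamma$ be a compact arc of a level curve $\HH_0=h$ along which neither $\omega_2$ nor the derivative of $\omega_1/\omega_2$ vanishes. Suppose that the resonant points of $\Gamma$ with nonconstant potential accumulate at an interior point, and that at one interior resonant point the global extrema of the potential are nondegenerate. Then for every small $\epsilon\neq0$ there is no nonexceptional first integral on the part of the level $\HH=h$ lying in a fixed neighborhood of $\Gamma\times\Tset^2$.
\end{cor}

\begin{proof}
Solve $\HH=h$ as $I_2=-H(I_1,\theta_1,\theta_2;\epsilon)$ and take $\theta_2$ as the time. Then $H_0'=\omega_1/\omega_2$, and $H_1=\HH_1/\omega_2$ at $\epsilon=0$, so Theorem~\ref{thm:main} applies.
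\end{proof}

\begin{rmk}
(i) We do not know whether exceptional integrals can occur under the hypotheses of Theorem~\ref{thm:main}. To this extent the fixed-parameter problem remains open. The proof gives no explicit value of $\epsilon_0$.

(ii) Every kind of real-analytic Bogoyavlenskij integrability of \eqref{eqn:sys} yields a first integral. If there are three commuting vector fields, one of them that of the system, then their determinant is conserved and is not identically zero. It vanishes on the hyperbolic periodic orbit provided by (A2), so it is nonconstant.
\end{rmk}

\section{Resonance Zones}

From now on $\omega'>0$, which can be arranged by replacing $H$ with $-H(I,\theta,-t)$. We fix a compact interval $U_0\subset U$, take $\epsilon\neq0$ small, and assume that \eqref{eqn:sys} has a first integral $F$. We write
\[
\lambda=\sqrt{|\epsilon|},\qquad z=(\theta,t),
\]
and denote mean values by $\langle\cdot\rangle$. Positive constants $c,C$ depend only on $H$ and $U_0$, and not on $\epsilon$ or $F$.

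By the KAM theorem \cite{AKN06}, two analytic invariant tori with irrational rotation numbers bound a region $\A\supset U_0\times\Tset^2$, which stays in a fixed compact subset of $U\times\Tset^2$. The Poincar\'e map $P$ of any section $t=\mathrm{const}$ of $\A$ is a twist map. By Birkhoff's theorem \cite{H83}, its noncontractible invariant circles are Lipschitz graphs.

\subsection{Invariant graphs}
The graph $I=p(z)$ of a smooth function is invariant exactly when the form $\alpha_p=p\,\d\theta-H(p,z)\,\d t$ is closed, that is,
\begin{equation}
p_t+\partial_\theta[H(p,z)]=0.
\label{eqn:pde}
\end{equation}
By an \emph{invariant graph} we mean a smooth real solution on $\Tset^2$, or a uniform limit of such solutions. Let $\rho(p)$ be its rotation number, and put
\[
A(p)=\langle p\rangle,\qquad E(p)=\langle H(p,z)\rangle .
\]
Then $\alpha_p$ is cohomologous to $A\,\d\theta-E\,\d t$. Along orbits the slope $s=p_\theta$ satisfies $\dot s=-H_{II}s^2-2H_{I\theta}s-H_{\theta\theta}$, and $\dot s=0$ where $s$ is extremal. Hence
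\begin{equation}
|p_\theta|\le C\lambda,\quad p=A+O(\lambda),\quad \rho=\omega(A)+O(\lambda),\quad E=H_0(A)+O(\lambda^2).
\label{eqn:lip}
\end{equation}
If $q$ is another invariant graph, integration of $\alpha_q-\alpha_p$ along any orbit on $p$ gives
\begin{equation}
\begin{split}
&E(q)-E(p)-\rho(p)(A(q)-A(p))\\
&\qquad=\lim_{T\to\infty}\frac1T\int_0^T\bigl[H(q,z)-H(p,z)-H_I(p,z)(q-p)\bigr]\d t .
\end{split}
\label{eqn:conv}
\end{equation}
The integrand lies between $c(q-p)^2$ and $C(q-p)^2$. Adding the same formula with $p$ and $q$ exchanged shows that $q>p$ implies $\rho(q)>\rho(p)$. It also shows that two graphs with the same rotation number $\rho$ have the same value of $E-\rho A$ and contain the same periodic orbits.

\subsection{Bands and zones}
Call a point $x$ \emph{regular} if $F-F(x)=\pm G^k$ near $x$ for some $k\ge1$ and some analytic $G$ with $\d G(x)\neq0$, and \emph{singular} otherwise. A section of $\A$ contains only finitely many singular points, since they are singular points of the reduced curves of finitely many critical levels. They are permuted by $P$, so they are periodic.

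\begin{lem}
\label{lem:local}
Let $x$ be a singular point on an invariant graph with rotation number $n/l$. Near $x$, in the section through $x$, there is an analytic function $u$ with an isolated critical point at $x$, with $u(x)=0$ and $u_{II}(x)>0$, such that $P^l$ is the time-$2\pi l$ map of the Hamiltonian $u$. Moreover, $F=f(u)$ with $f$ analytic.
\end{lem}

\begin{proof}
Limits of tangent lines to smooth invariant graphs give a solution of the variational equation along the orbit of $x$ whose $\theta$-component never vanishes. By Sturm's theorem the entry $\partial\theta/\partial I$ of $\mathrm{D}P^{jl}(x)$ is positive for all $j\ge1$. Hence the eigenvalues of $\mathrm{D}P^l(x)$ are positive, and $P^l$ acts on each jet space at $x$ with positive eigenvalues. Its real logarithm is a formal vector field preserving $F$ and the area. Write its Hamiltonian as $2\pi l\,u$, where $u$ is a formal series with $u(x)=0$. The positivity of the above entry gives $u_{II}(x)>0$. So $u=w^2-W(\theta)$ in formal coordinates $(w,\theta)$.

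We use the following consequence of Artin's approximation theorem \cite{A68}: a formal series $y(x)$ is convergent if it satisfies $\Psi(x,y(x))=0$ for a nonzero convergent series $\Psi$.

If $W=0$, then $F$ is a series in $w$. Thus $\pm(F-F(x))=G^k$ with $\d G(x)\neq0$, the root $G$ converges, and $x$ is regular. Therefore $W\neq0$. Since $F-F(x)$ vanishes on the branches $w=\pm\sqrt W$, it is divisible by $u$, and the quotient again commutes with $u$. Repeating the division gives $F=f(u)$ formally. Hence $\pm(F-F(x))=G^k$, where $G$ converges and $u=\chi(G)$ for an invertible formal series $\chi$.

Let $\varphi^s$ be the Hamiltonian flow of $G$. The series $\tau=2\pi l\chi'(G)$ satisfies the analytic equation $\varphi^{\tau}=P^l$, so it converges. Restriction to the vertical line through $x$ shows that $\chi$ converges.
\end{proof}

In this situation $P^l-\mathrm{id}$ is the product of the vector field of $u$ and a matrix function, which is invertible near a degenerate critical point. Hence
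\begin{equation}
\text{an isolated degenerate critical point of $u$ gives (ii) of Definition~\ref{dfn:exc}.}
\label{eqn:par}
\end{equation}

A \emph{regular graph} is an invariant graph on which $F$ is constant and all of whose points are regular.

\begin{prop}
\label{prop:zones}
There are finitely many disjoint \emph{zones} $Z=\{q^-(z)\le I\le q^+(z)\}$ in $\A$, bounded by invariant graphs, with the following properties.
\begin{enumerate}
\item[\rm(i)] Each component of their complement, called a \emph{band}, is analytically foliated by regular graphs parametrized by $A$, and $\d E/\d A=\rho$ is strictly increasing on it.
\item[\rm(ii)] The graphs $q^\pm$ have the same rational rotation number $\rho_Z$ and the same value $E_Z$ of $E-\rho_ZA$. Their intersection is the nonempty set of their singular points.
\item[\rm(iii)] The function $u=E-\rho_ZA-E_Z$ on the two bands adjacent to $Z$ extends analytically to a neighborhood of $\partial Z$, where $F=f(u)$ with $f$ analytic. Near singular points it is the function of Lemma~{\rm\ref{lem:local}}, and at the other points of $q^\pm$ we have $\pm u_I>0$.
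\end{enumerate}
\end{prop}

\begin{proof}
Near a regular graph we have $F=\mathrm{const}\pm G^k$, where $G$ is chosen positive above the graph. Since the graph is Lipschitz, $G_I>0$. The nearby levels of $G$ are regular graphs. This gives open families as in (i), the formula for $\d E/\d A$ following from \eqref{eqn:conv}. The two KAM tori are regular graphs.

Follow such a family upward from the lower torus. If it does not reach the upper one, its supremum $q^-$ contains a singular point. Let $q^+$ be the infimum of the regular graphs above $q^-$. Then $F$ is constant on each of $q^\pm$.

Suppose that $q^\pm$ were disjoint. In a section, the annulus between them contains no noncontractible circle of a noncritical level. Indeed, $P$ permutes the finitely many such circles of a level in an order-preserving way, so each is invariant and gives a regular graph. It follows that $q^\pm$ lie in the same component of a level set, for otherwise a circle of a nearby noncritical level would separate them. This component is a finite one-dimensional complex. Some power of $P$ therefore preserves an arc joining $q^-$ to $q^+$, so $\rho(q^-)=\rho(q^+)$, which is impossible for disjoint graphs.

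Thus $q^\pm$ meet. They have the same rotation number $\rho_Z=n/l$, and share their singular points since these are periodic. Near a singular point $x$, write the function of Lemma~\ref{lem:local} as $u=w^2-W(\theta)$ with $w_I>0$. The graphs $q^\pm$ lie in $u=0$, so $W\ge0$. Since they are limits of regular graphs from above and from below, respectively, they are the branches $w=\pm\sqrt W$. They cannot meet at a regular point, since they would then coincide up to the next singular point. The multiplicity of $F-F(x)$ is constant along $q^+\cup q^-$. Hence a root $G$ as in the proof of the lemma extends to a neighborhood of $\partial Z$, and its small positive levels are regular graphs on both sides of $Z$.

On either side, let $p_e$ be the one of these graphs on which $u=e$ near $x$. The closed form $\partial_e\alpha_{p_e}=\partial_ep_e\,(\d\theta-H_I\d t)$ vanishes along orbits. Integrate it over the loop that follows an orbit for the time $2\pi l$ from a point near $x$ and returns within the section. Since $\partial_ep_e=1/u_I$ near $x$, we get $2\pi\,\partial_e(nA-lE)=-2\pi l$. Thus $E-\rho_ZA-E_Z=e$, and (iii) follows.

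We now continue upward from $q^+$. The process ends because each zone contains new singular points.
\end{proof}

\subsection{Matching of second neighbors}
A function $D(x)$, defined for small $x>0$, has \emph{type} $k$ if it is comparable, as $x\to0$, to
\[
x\log(1/x)\quad\text{for }k=2,\qquad x^{1/2+1/k}\quad\text{for }k\ge3 .
\]
No uniformity in $\epsilon$ is meant here. If $W\ge0$ is analytic on a compact interval and $k\ge2$ is the highest order of its zeros, then
\begin{equation}
\int\bigl(\sqrt{W+x}-\sqrt W\bigr)\d\theta\quad\text{and}\quad
\int\bigl(\sqrt W-\sqrt{(W-x)_+}\bigr)\d\theta
\label{eqn:type}
\end{equation}
have type $k$, since both integrands are comparable to $x/\sqrt{W+x}$. Positive weights and terms $O(x)$ do not change the type.

\begin{lem}
\label{lem:type}
Let $D$ have type $k$, and let $\psi(D(x))=f(x)$, where $\psi$ and $f$ are nonconstant and analytic near $0$. Then $k\ge3$, and $\psi-\psi(0)$ vanishes to order at least three.
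\end{lem}

\begin{proof}
If $i$ and $j$ are the orders of $f-f(0)$ and $\psi-\psi(0)$, then $D$ is comparable to $x^{i/j}$. So $k\ge3$ and $1/2<i/j<1$, which requires $j\ge3$.
\end{proof}

\begin{lem}
\label{lem:match}
Let $F$ be nonexceptional, and let $u_1$ be the function $u$ of a zone $Z_1$. If one of the adjacent bands ends at another zone $Z_2$, then the supremum of $u_1$ on this band is at least its supremum on the other adjacent band. In particular, the two suprema are equal if both bands end at zones.
\end{lem}

\begin{proof}
On each of the two bands $u_1$ is an analytic parameter of the foliation, so $F$ is an analytic function of $u_1$. By Proposition~\ref{prop:zones}(iii) it is the same function on both. Let $\bar u$ be the supremum on the band ending at $Z_2$. If the assertion fails, this function is analytic at $\bar u$, and we can write $F=\psi(\bar u-u_1)$ with $\psi$ analytic at $0$.

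Consider the graph in the band ending at $Z_2$ on which $u_2=e$, and let $J_2(e)$ be its distance from $Z_2$ in the parameter $A$. On this graph
\begin{equation}
\bar u-u_1=D_2(e):=|\rho_2-\rho_1|J_2(e)-e,\qquad F=f_2(e),
\label{eqn:D}
\end{equation}
where subscripts refer to the zones. Near the singular points the graph is $w=\pm\sqrt{W+e}$. By \eqref{eqn:type}, $D_2$ has type $k$, where $k$ is the highest order of the zeros of the functions $W$. Lemma~\ref{lem:type} now gives (i) of Definition~\ref{dfn:exc} on the graph $u_1=\bar u$ in the other band, and gives (ii) by \eqref{eqn:par}.
\end{proof}

\section{Continuation into the Islands}

In this section we extend $u$ to the whole of a zone that is not too close to the others. The first integral $F$ may be exceptional here.

\subsection{Complex invariant graphs}
Fix a small $\kappa_0>0$ and a rectangle $\D\subset\Cset$, symmetric about $\Rset$, which contains the $2\kappa_0$-neighborhood of the actions of $\A$. We choose them so that $H$ is holomorphic for $I$ near $\overline\D$ and $\theta$ in a fixed strip, with $\re H_{II}\ge c$. Then $\im H_I\ge c\im I$ when $\im I\ge0$ and $z$ is real. A \emph{positive solution} is a smooth solution $p$ of \eqref{eqn:pde}, for real $z$, with values in $\D$ and $\im p>0$. Its domain is $\Tset^2$ unless stated otherwise. We define $\alpha_p$, $A$ and $E$ as before.

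For positive solutions \eqref{eqn:pde} is an elliptic equation of Beltrami type. We use the following standard facts \cite{AIM09,M66}. The solutions are real-analytic, and those with values in a compact subset of $\D\cap\{\im I>0\}$ are locally precompact in $C^\infty$. If $\Phi(I,z)$ is holomorphic in $I$ and conserved by the flow, then $\Phi(p(z),z)$ is annihilated by $\partial_t+H_I\partial_\theta$. It is therefore holomorphic for the complex structure defined by $\d\theta-H_I\d t$, and obeys the maximum principle and unique continuation.

\begin{lem}
\label{lem:pos}
{\rm(i)} Distinct positive solutions have disjoint graphs.

{\rm(ii)} The positive solutions near a given one form a holomorphic family parametrized by $A$, with $\partial_Ap$ nowhere zero and $\d E/\d A\notin\Rset$.

{\rm(iii)} If $p,q$ are uniform limits of positive or real solutions and $\rho\in\Rset$, then
\begin{equation}
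c\bigl\langle|p-q|^2(\im p+\im q)\bigr\rangle\le
\im\bigl[(\delta E-\rho\,\delta A)\,\overline{\delta A}\,\bigr],
\label{eqn:mono}
\end{equation}
where $\delta A=A(p)-A(q)$ and $\delta E=E(p)-E(q)$.
\end{lem}

\begin{proof}
Write $\alpha_p-\alpha_q=(p-q)(\d\theta-b\,\d t)$, where $b$ is the mean of $H_I$ on the segment from $q$ to $p$. Then $\im b\ge c(\im p+\im q)$. For positive solutions this closed form is a holomorphic differential on a torus, so it vanishes everywhere or nowhere. This proves (i).

Next write $p-q=\delta A+s_\theta$ and $b(p-q)=\delta E-s_t$ with $s$ periodic. Then $\langle b|p-q|^2\rangle=\delta E\,\overline{\delta A}-\langle s_t\bar s_\theta\rangle$. The last mean is real, which proves (iii).

For (ii), apply the implicit function theorem in Sobolev spaces to $s_t+H(A+s_\theta,z)=E$, with unknowns $E$ and $s$, where $\langle s\rangle=0$. The operator $\partial_t+H_I\partial_\theta$ is a $\bar\partial$-operator on a torus. Its kernel consists of the constants. Its range is annihilated by the coefficient $w$ of the holomorphic differential $w(\d\theta-H_I\d t)$, and has codimension one. The constants complement the range, since $2\pi\langle w\rangle$ is a period and hence nonzero. Finally, $\partial_A\alpha_p$ is a holomorphic differential with periods $2\pi$ and $-2\pi\,\d E/\d A$.
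\end{proof}

The integral $F$ is holomorphic in $I$ near $\D_F=\{I\in\overline\D:|\im I|\le2\kappa\}$ for some $\kappa>0$, over which we have no control. It is nonconstant on every vertical line, since it is nonconstant on a band. Taking Hausdorff limits of connected sets, we obtain the following continuity of roots.
\begin{enumerate}
\item[\bf(R)] For every $\eta>0$ there is $\eta'>0$ such that a connected subset of $\D_F$ has diameter less than $\eta$ if, for some $z$, the oscillation of $F(\cdot,z)$ on it is less than $\eta'$.
\end{enumerate}

\begin{lem}
\label{lem:ext}
Let $O'\subsetneq\Tset^2$ be a compact smooth surface with boundary, and let $p_j\to p_*$ smoothly near $O'$, all of them being positive solutions there. Let $\hat p(z,\sigma)$ be a family of solutions near $\partial O'$, holomorphic for small $\sigma\in\Cset$, with $\hat p(\cdot,\sigma_j)=p_j$ for some nonzero $\sigma_j\to0$. Then $\hat p$ extends, for small $\sigma$, to a holomorphic family of solutions on $O'$. The extension is the only solution smoothly close to $p_*$ with the given values near $\partial O'$.
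\end{lem}

\begin{proof}
Take a cutoff function $\chi$ equal to one near $\partial O'$, and look for the solution in the form $p_*+\chi(\hat p-p_*)+w$, with $w$ in the Sobolev space $W^{3,2}_0(O')$. The linearization of \eqref{eqn:pde} maps this space into $W^{2,2}(O')$. It has closed range by the elliptic estimate, and it is injective by unique continuation. Project the equation orthogonally onto this range. The implicit function theorem gives a unique small solution $w(\sigma)$, holomorphic in $\sigma$. By uniqueness it yields $p_j$ when $\sigma=\sigma_j$ and $j$ is large. Hence the rest of the equation, and the restriction of $w(\sigma)$ to $\{\chi=1\}$, vanish at these $\sigma_j$ and therefore identically.
\end{proof}

\subsection{An a priori bound}
Let $Z$ be a zone and let $\gamma\subset\Tset^2$ be the projection of a periodic orbit in $q^+\cap q^-$. The \emph{gap} $g$ is the greatest length of a $\theta$-interval in $\Tset^2\setminus\gamma$, and the \emph{height} is $h=\max(q^+-q^-)$. By \eqref{eqn:lip},
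\begin{equation}
h\le Cg\lambda .
\label{eqn:height}
\end{equation}

\begin{lem}
\label{lem:bound}
If $\kappa_0$ is small enough, there is a constant $C_1$ with the following property. Let $p$ be a uniform limit of positive solutions whose graph lies in $Z$ over the projection of some orbit contained in $Z$. If $\mu=\max|p-q^+|\le\kappa_0$, then
\[
\mu\le C_1g\max(\lambda,\max\im p).
\]
\end{lem}

\begin{proof}
Suppose the contrary. Shift time so that $\mu$ is attained at $z_*=(\theta_*,0)$, and let $(I_*(t),\theta_*(t))$ be the orbit on $q^+$ above $z_*$. Put $Y_*=p(z_*)-q^+(z_*)$, $b=\omega'(A(q^+))$ and $\tau=Lg/\mu$, where $L$ is a large constant, and introduce
\[
y=\frac{I-I_*(t)}{Y_*},\qquad x=\frac{\theta-\theta_*(t)}{b\tau Y_*},\qquad s=\frac t\tau .
\]
We take $1\ll L\ll C_1$. In this proof $o(1)$ denotes a quantity that is small together with $1/L$, $L/C_1$, $\kappa_0$ and $\epsilon$. Since $\lambda\tau\le L/C_1$, the equations of motion for bounded $x,y$ read
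\[
\d x/\d s=y+o(1),\qquad \d y/\d s=o(1).
\]
On complex trajectories starting from the graph of $p$ we have $|\im\theta|\le C\tau\max\im p=o(1)$ during the time $\tau$. So they stay in the domain of $H$.

Projections of orbits in $Z$ do not cross $\gamma$. Therefore the projected orbit in the hypothesis has two lifts to $\Rset^2$ which lie on opposite sides of $\theta_*(t)$, within the distance $2g$. Let $Q$ be the region between them with $|t|\le\tau$. On the graph of $p$ over $Q$ we have $x=o(1)$ and $|y|\le1+o(1)$. On its two sides $y=o(1)$, by \eqref{eqn:lip} and \eqref{eqn:height}.

Let $(x_0,y_0)$ be the position at $s=0$ of the trajectory through a given point. The conserved function $\Phi=y_0-x_0^2/4$ equals $y-s^2y^2/4+o(1)$ on the graph over $Q$. It equals $1$ at $z_*$ and is $o(1)$ on the sides. On the ends $s=\pm1$ its real part is at most $3/4+o(1)$, because $\re(y-y^2/4)\le3/4$ for $|y|\le1$. This contradicts the maximum principle for the positive solutions approximating $p$.
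\end{proof}

\subsection{Sweeping a zone}
For small $e$ with $\im e\ge0$, the equation $u=e$ has solutions $I=p_\pm(z,e)$ close to $q^\pm$. Near the singular orbits, where $u=w^2-W(z)$, they are given by $w=\pm\sqrt{e+W}$. If $\im e>0$ they take no real values, and $p_+$ and $\bar p_-$ are positive solutions. For small $v>0$ we put
\[
M(v)=\im A(p_+(\cdot,-v))=-\im A(p_-(\cdot,-v)).
\]
This is the imaginary part that the action acquires inside the islands.

\begin{prop}
\label{prop:sweep}
Let $d$ be the least vertical distance from $Z$ to the other zones and to $\partial\A$. Assume one of the following, where $g_0,C_0>0$ are suitable constants:
\begin{enumerate}
\item[\rm(a)] $g\le g_0$ and $d\ge C_0g\lambda$;
\item[\rm(b)] $d\ge d_0>0$, and $|\epsilon|$ is sufficiently small in terms of $d_0$.
\end{enumerate}
Then $u$ extends analytically to a neighborhood of $Z$, and $F=f(u)$ with $f$ analytic on $[-m,0]$, where $-m=\min_Zu$. In the section $t=0$, the map $P^l$ is the time-$2\pi l$ map of $u$, and $u=w^2-W(\theta)$ with $W\ge0$ analytic, $\max W=m$, and $w_I>0$ on $w=0$. The function $M$ extends to $[0,m]$ as
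\begin{equation}
M(v)=\frac1{4\pi}\int_0^{2\pi}\sqrt{a(\theta,v)\,(v-W(\theta))_+}\,\d\theta\le Ch,
\label{eqn:M}
\end{equation}
where $a$ is positive and analytic on $\Tset\times[0,m]$.
\end{prop}

\begin{proof}
Say that $Z$ is \emph{swept down to} $e^*<0$ if $p_\pm$ and $f$ extend continuously to a neighborhood $B$ of $(e^*,0]$ in the closed upper half-plane, holomorphically for $\im e>0$, so that the following hold.
\begin{enumerate}
\item[(S1)] For $\im e>0$, the functions $p_+(\cdot,e)$ and $\bar p_-(\cdot,e)$ are positive solutions.
\item[(S2)] $F(p_\pm(z,e),z)=f(e)$ near every point $(z,e)$ at which $p_\pm$ is real.
\item[(S3)] For each $e\in(e^*,0]$ there is a $z$ such that $p_+(z,\cdot)$ is real on $[e,0]$.
\end{enumerate}
This is the case if $|e^*|$ is small. By analytic continuation, $E-\rho_ZA-E_Z=e$ for both $p_\pm(\cdot,e)$.

\smallskip
\emph{Step 1: consequences of} (S1).
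Let $e$ be real. Applying \eqref{eqn:mono} to $p_+$ and $\bar p_-$ shows that at each $z$ the values $p_\pm$ are both real or are complex conjugate. So $S=p_++p_-$ and $\Delta=(p_+-p_-)^2$ extend holomorphically in $e$ across the real axis. They are jointly analytic in $(z,e)$. Indeed, they are analytic in $z$ for nonreal $e$, so by Baire's theorem their Fourier coefficients decay exponentially, uniformly for $e$ in some disk. By the two-constants theorem they then do so locally uniformly for all $e$.

Let $O$ be the set of $z$ for which $\Delta(z,\cdot)$ has a zero in $(e^*,0]$, and let $-W(z)$ be the largest zero. Its order is at most two, since $\im(p_+-p_-)>0$ for $\im e>0$. At a double zero both $p_+(z,\cdot)$ and $\bar p_-(z,\cdot)$ would cover a half-disk about the same real point, contrary to Lemma~\ref{lem:pos}(i). So the zero is simple, $O$ is open, and $W$ is analytic on $O$. Note that $\gamma\subset O$.

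Above this zero $p_+$ is real and increasing in $e$, and $p_-$ is real and decreasing. Let $\Sw$ be the set of the real points $(p_\pm(z,e),z)$ with $e>e^*$, and with $e\ge-W(z)$ if $z\in O$. It contains the part of $Z$ over $O$. At its points the equation
\begin{equation}
(2I-S(z,u))^2=\Delta(z,u)
\label{eqn:quad}
\end{equation}
has the simple root $u=e$. Hence $\Sw$ is open, and $u$ is analytic near it. It is conserved, since its nonreal levels solve \eqref{eqn:pde}. Moreover:
\begin{enumerate}
\item[\bf(B)] Near a point of $\Sw$ or of a band adjacent to $Z$, every point with $\im I>0$ and $u\notin\Rset$ lies on a positive solution with $E-\rho_ZA-E_Z=u$.
\end{enumerate}
In the bands, (B) follows by complexifying the parameter of the foliation.

\smallskip
\emph{Step 2: bounds.}
For $e\in(e^*,0)$ the subset $\{e\le u\le0\}$ of $\Sw$ is compact. So $Z_e=Z\setminus\{u>e\}$ is compact and invariant, and it is nonempty by (S3). Over its projection the graphs of $p_\pm(\cdot,e)$ lie in $Z$. Thus Lemma~\ref{lem:bound} applies to $p_+$ and $\bar p_-$. In case (a) it gives $\mu\le C_1g\lambda$, provided $C_1g_0<1$.

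In case (b) fix $\kappa_1\ll\min(d_0,\kappa_0)$. The implicit function argument of Lemma~\ref{lem:pos}(ii), started from the constant solutions at $\epsilon=0$, gives positive solutions of the form $A+O(\epsilon)$ through all relevant points with $\im I=\kappa_1$. Since $p_\pm(\cdot,e)$ take real values, Lemma~\ref{lem:pos}(i) forces $|\im p_\pm|\le\kappa_1$, and so $\mu\le C\kappa_1$. In both cases, continuity in $e$ starting from $e=0$ yields
\begin{equation}
|p_\pm(z,e)-q^+(z)|\le\tfrac12\min(d,\kappa_0)\qquad(e^*<e\le0).
\label{eqn:near}
\end{equation}

We claim that for $z_0\in O$ and $e^*\le e_0<-W(z_0)$,
\begin{equation}
\liminf|\im p_\pm(z,e)|>0\quad\text{as }(z,e)\to(z_0,e_0),\ e\in(e^*,0).
\label{eqn:away}
\end{equation}
Otherwise a sequence of these values tends to a real point over $z_0$. By \eqref{eqn:near} this point is in $\Sw$ or in an adjacent band, and there $u\ge-W(z_0)>e_0$. Moving $e$ slightly into the upper half-plane and using (B), we get two distinct positive solutions through one point, which is impossible.

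\smallskip
\emph{Step 3: continuation past $e^*$ away from the real locus.}
We treat $p=p_+$, the argument for $p_-$ being the same. The compact set $K=\Tset^2\setminus O$ is nonempty by (S3), and $p(\cdot,e)$ is real on it for real $e$. By (S2) and unique continuation, $F(p,z)=f(e)$ on every component of $\{\im p<2\kappa\}$ that meets $K$. By (R), there is a neighborhood $N$ of $K$, independent of $e\in(e^*,0)$, on which
\[
\im p<\kappa,\qquad F(p,z)=f(e),
\]
and on which the functions $p(\cdot,e)$ are equicontinuous. Using \eqref{eqn:away}, choose $e_j\downarrow e^*$ so that $p(\cdot,e_j)\to p_*$ uniformly on $\Tset^2$ and smoothly on compact subsets of $O$. Then $f(e_j)$ tends to some $c^*$. Since $f$ is constant on no interval, we may assume $f(e_j)\neq c^*$.

On each component of $N\cap O$ write $F-c^*=a_*(z)(I-p_*)^k+\cdots$ with $a_*\not\equiv0$. The conservation of $F$ gives $(\partial_t+H_I\partial_\theta)a_*=k\,a_*\,\partial_\theta[H_I(p_*,z)]$. This equation is elliptic, so the zeros of $a_*$ are isolated. Choose a compact smooth surface $O'\subset O$ which contains $\gamma$ and $\Tset^2\setminus N$ in its interior, and whose boundary avoids these zeros. Let $N'$ be the closure of its complement.

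Let $k$ now be a common multiple of the exponents occurring on $\partial O'$, and choose $\sigma_j$ with $\sigma_j^k=f(e_j)-c^*$. Near each point of $\partial O'$, the roots of $F=c^*+\sigma^k$ close to $p_*$ are finitely many holomorphic functions of $\sigma$. For $\sigma\neq0$ they are simple and solve \eqref{eqn:pde}. After passing to a subsequence, one of them equals $p(\cdot,e_j)$ at $\sigma_j$ for all $j$. These local choices agree on overlaps by the identity theorem. Lemma~\ref{lem:ext} extends them to a family $\hat p(z,\sigma)$ on $O'$.

The holomorphic function $e(\sigma)=-E_Z-(2\pi l)^{-1}\oint_\gamma\alpha_{\hat p}$ satisfies $e(\sigma_j)=e_j$, so it is nonconstant and $e(0)=e^*$. Take a small closed upper half-disk $B_0$ centered at $e^*$, and then a large $j$. For $e\in B$ near $e_j$ we still have $F(p,z)=f(e)$ near $N'$. By the uniqueness in Lemma~\ref{lem:ext}, we have for these $e$
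\begin{equation}
p=\hat p(\cdot,\sigma(e))\ \text{ on }O',\qquad
F(p,z)=f(e)=c^*+\sigma(e)^k\ \text{ on }N',
\label{eqn:two}
\end{equation}
where $\sigma(e)$ is a branch of the inverse of $e(\sigma)$. Continue $\sigma(e)$, and with it $f$, to $B_0$. Since $B_0$ is small, for $e\neq e^*$ we have $f'(e)\neq0$, and $f(e)$ is not a critical value of $F$ on $(\overline\D\cap\Rset)\times\Tset^2$.

\smallskip
\emph{Step 4: continuation on the whole torus.}
Using Lemma~\ref{lem:pos}(ii), continue the positive solutions $p(\cdot,e)$ along a path in the interior of $B_0$. The relations \eqref{eqn:two} persist. By (R) the solutions stay close to $p_*$, and they converge uniformly to a function $p_0$ as $e$ approaches any point $e_0$ up to which the continuation is possible. If $p_0$ takes no real value, it is a positive solution and the continuation goes on.

Suppose that the set $R=\{z:p_0(z)\in\Rset\}$ is nonempty. Then $f(e_0)$ is real. The set $R$ is compact and disjoint from $O'$. It is subanalytic, because on $N'$ the function $p_0$ is a continuous selection of roots of an analytic equation. If $R$ contained a noncontractible loop, this loop would be homologous to a nonzero multiple of $\gamma$, being disjoint from $\gamma$. As $\alpha_{p_0}$ is real on $R$, this would give $\im e_0=0$. Therefore a component of $R$ lifts to a compact set $R_0\subset\Rset^2$.

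Near each point of the graph of $p_0$ over $R_0$, choose real-analytic coordinates $(F,\zeta,t)$, where $\zeta$ is conserved and $\d\zeta\wedge\d F=\d\theta\wedge\d I$ on sections. For $e$ on the path near $e_0$ we have $F_I\partial_ep=f'(e)$, and hence locally
\[
\frac{\partial_e\alpha_p}{f'(e)}=\frac{\d\theta-H_I\,\d t}{F_I}=\d\bigl[\zeta(p(z,e),z)\bigr].
\]
Let $\eta_e$ be the imaginary part of the primitive of this form on $\Rset^2$, normalized to vanish at a point $z_0\in R_0$. Since $R_0$ is connected, $\eta_e$ converges near $R_0$, as $e\to e_0$, to the function given locally by $\im\zeta(p_0(z),z)$. This function vanishes only where $p_0$ is real. So for $e$ near $e_0$ the function $\eta_e$ has no zero on the boundary of a small neighborhood of $R_0$. But $\eta_e$ has no critical point in $\Rset^2$, because $\partial_e\alpha_p$ is a nonvanishing holomorphic differential. Its level curve through $z_0$ is therefore unbounded, which is a contradiction.

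By the monodromy theorem $p$ extends to the interior of $B_0$, and by (R) it extends continuously to $B_0$. Thus (S1) and (S2) hold beyond $e^*$.

\smallskip
\emph{Step 5: conclusion.}
Let $e^*$ be the lowest level down to which $Z$ is swept. It is finite, since $A$ and $E$ are bounded. By Steps 3 and 4 only (S3) can fail below $e^*$. So for the extended family $O=\Tset^2$, $\Sw\supset Z$ and $m=\max W=-e^*$. By \eqref{eqn:away}, $\Delta=a\cdot(e+W)$ with $a>0$ for $-m\le e\le0$. Then \eqref{eqn:quad} gives the stated form of $u$, and $\im p_+=\frac12\sqrt{(-\Delta)_+}$ gives the integral in \eqref{eqn:M}. The statement about $P^l$ follows by analytic continuation. If $W(z)=m$, then $2f=F(p_+,z)+F(p_-,z)$ near $[-m,0]$. This is an analytic function of $S$ and $\Delta$, so $f$ is analytic.

Finally, \eqref{eqn:mono} for $p_+(\cdot,-v)$ and $q^+$ gives $cM^3\le vM$, so $M\le C\sqrt m$. The computation \eqref{eqn:conv}, for $p=p_+(\cdot,-m)$ and $q=q^+$ along an orbit in $\{u=-m\}$, gives $m\le Ch^2$.
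\end{proof}

\section{Proofs of the Main Results}

Since chains have no accumulation points in $U$, it suffices to prove Theorem~\ref{thm:chain}. Let $\epsilon\to0$ along a sequence of constant sign for which nonexceptional first integrals exist. We pass to subsequences freely. By a diagonal argument we may take $U_0$ arbitrarily large.

Regard $E$ as a function of $A$, extended across each zone as an affine function with slope $\rho_Z$. It is convex and of class $C^1$. By \eqref{eqn:lip} it converges to $H_0$, together with its derivative.

\subsection{The limit near a resonance}
Let $I_*$ be resonant with $\omega_*=\omega(I_*)=n/l$, and put $b=\omega'(I_*)$ and $V=V_{I_*}$. Take scales $\ell\ge\lambda$ with $\ell\to0$ and $\epsilon/\ell^2\to\sigma$, and set $I=I_*+\ell y$. Then, on fixed bounded complex domains,
\begin{equation}
P^l(\theta,y)=(\theta+2\pi n,y)+2\pi l\,\ell\,\bigl(by,-\sigma V'(\theta)\bigr)+o(\ell).
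\label{eqn:map}
\end{equation}

Consider invariant graphs $p$ with $(A(p)-I_*)/\ell\to J$. By \eqref{eqn:pde} and \eqref{eqn:lip}, a subsequence of $(p-I_*)/\ell$ converges uniformly to a Lipschitz function $y(\theta-\omega_*t)$ with mean $J$. Integrating $\alpha_p$ along the closed lines $\theta=\phi+\omega_*t$, we find
\begin{equation}
\tfrac12by^2+\sigma V=\E:=\lim\ell^{-2}\bigl[E-H_0(I_*)-\omega_*(A-I_*)\bigr].
\label{eqn:pend}
\end{equation}
Hence $\E$ is a function of $J$. If $\E>\max\sigma V$, then $y$ has constant sign and $|J|=\langle\sqrt{2(\E-\sigma V)/b}\rangle$. Let $J_s$ be the value of this mean at $\E=\max\sigma V$. Then $\E(J)=\max\sigma V$ for $|J|\le J_s$. The function $\E(J)$ is of class $C^1$, superlinear, and strictly convex for $|J|>J_s$. The two boundaries of a zone touch, so their limits either coincide or both have $|J|\le J_s$. It follows that the rescaled function $E$ converges to $\E$, and by convexity so does its derivative.

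\begin{lem}
\label{lem:open}
If $I_*\in\P$, then for small $\epsilon$ there is a zone with rotation number $\omega(I_*)$.
\end{lem}

\begin{proof}
Otherwise a graph $p$ in a band has this rotation number. It carries the positive invariant density $\partial_Ap$, so all its points are fixed by $P^l$. Take $\ell=\lambda$. Then \eqref{eqn:map} gives $y\equiv0$, and $V$ is constant by \eqref{eqn:pend}.
\end{proof}

In the next lemma we work either in the rescaled variables, or in the original ones with $\E=H_0$ on $U$.

\begin{lem}
\label{lem:next}
Let $Z'$ and $Z$ be consecutive zones. Suppose that the upper boundary of $Z'$ tends to $J'$ and the lower boundary of $Z$ to $J>J'$, with $J>J_s$ in the rescaled case. If the domain of $\E$ contains a point $J''>J$ with
\[
\E(J'')-\E(J')=\E'(J)(J''-J'),
\]
then the next zone above $Z$ exists and tends to $J''$. Otherwise no zone above $Z$ remains in a compact part of the domain.
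\end{lem}

\begin{proof}
Zones shrink to points where $\E$ is strictly convex. The function $u$ of $Z$, rescaled if necessary, converges to the difference between $\E$ and its tangent line at $J$. Now apply Lemma~\ref{lem:match} to the two bands adjacent to $Z$.
\end{proof}

\subsection{The nondegenerate zone}
Let $Z_0$ be the zone with rotation number $\omega(I_0)$, and denote the following zones by $Z_1,Z_2,\ldots$ as long as they exist. Take $I_*=I_0$ and $\ell=\lambda$. The singular points of $\partial Z_0$ in the section $t=0$ are fixed by $P^l$. By \eqref{eqn:map} and \eqref{eqn:pend} they tend to points with $y=0$ at which $\sigma V$ is maximal.

By (A2), Lemma~\ref{lem:moser} applies at each of them. It gives symplectic coordinates $(\xi,\eta)$ on a neighborhood of fixed size in the $(\theta,y)$-plane. By the uniqueness of the formal logarithm, $u_0=\lambda^2N(\xi\eta)$ in these coordinates, with $c\le N'\le C$. The relation $F=f_0(u_0)$ continues analytically to the real part of a smaller neighborhood of fixed size. In particular, $f_0$ is analytic for $|e|\le c\lambda^2$, and
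\begin{equation}
\text{each of these neighborhoods contains no other singular point.}
\label{eqn:clean}
\end{equation}

For small $v>0$, the conjugate arcs $p_\pm(\theta,0,-v)$ near such a point form the vanishing cycle of the level $u_0=-v$. The integral of $I\,\d\theta$ over this cycle is $\pm2\pi i\lambda\xi\eta$. Hence $M_0(v)=\frac\lambda2\sum|\xi\eta|$, the sum being taken over the singular points. This formula extends $M_0$ analytically to $[0,c\lambda^2]$, with derivative at least $c/\lambda$. We conclude that
\begin{equation}
f_0(-v)=\psi(M_0(v)),\qquad\text{with $\psi$ analytic on }[0,c\lambda].
\label{eqn:psi}
\end{equation}

\begin{prop}
\label{prop:key}
It is impossible that Proposition~{\rm\ref{prop:sweep}} applies to $Z_2$, that $Z_2$ has height $o(\lambda)$, and that $r=(\rho_2-\rho_1)/(\rho_1-\rho_0)$ stays bounded.
\end{prop}

\begin{proof}
Assume all three, and fix a small $\epsilon$ in the sequence. Define $D_2$ by \eqref{eqn:D}, and define $D_0$ in the same way on the band between $Z_0$ and $Z_1$. By Lemma~\ref{lem:match} the two suprema $\bar u$ are equal. So $\Phi=D_0^{-1}\circ D_2$ satisfies $f_0\circ\Phi=f_2$, and hence is a convergent Puiseux series, comparable to a power $e^\beta$. Since $D_0$ has type $2$, the function $D_2$ is comparable to $e^\beta\log(1/e)$. This forces $D_2$ to have type $2$ and $\beta=1$. Thus $f_0-f_0(0)$ and $f_2-f_2(0)$ have the same order, and $\Phi$ is analytic with $\Phi'(0)>0$.

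Continue the identity $D_2=D_0\circ\Phi$ through the upper half-plane to $e=-v<0$ and take imaginary parts. This gives $M_0(-\Phi(-v))=rM_2(v)$. By \eqref{eqn:psi}, for small $v>0$,
\begin{equation}
f_2(-v)=\psi(rM_2(v)).
\label{eqn:rel}
\end{equation}

Let $W$ be the function of Proposition~\ref{prop:sweep} for $Z_2$. As $v$ increases, follow the components of $\{W<v\}$ that contain zeros of $W$. Let $v_*\in(0,m]$ be the first value at which one of their endpoints is a critical point of $W$. For $v\le v_*$, let $\delta(v)$ be the contribution of these components to \eqref{eqn:M}. It is analytic on $(0,v_*)$, since the endpoints are simple zeros of $v-W$. It equals $M_2$ for small $v$, and $0<\delta\le Ch=o(\lambda)$. So $r\delta$ stays inside the interval in \eqref{eqn:psi}, and \eqref{eqn:rel} continues to
\[
f_2(-v)=\psi(r\delta(v)),\qquad 0<v\le v_*.
\]

By \eqref{eqn:type}, $\delta(v_*)-\delta(v_*-x)$ has type $k$, where $k\ge2$ is the highest order of $v_*-W$ at the endpoints. The function $f_2$ is analytic at $-v_*$. By Lemma~\ref{lem:type}, $k\ge3$ and $\psi-\psi(r\delta(v_*))$ vanishes at $r\delta(v_*)$ to order at least three. The first fact gives (ii) of Definition~\ref{dfn:exc}, by \eqref{eqn:par}. The second gives (i) on a level surface of $u_0$ near the hyperbolic orbit of $Z_0$. So $F$ is exceptional, which is a contradiction.
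\end{proof}

\subsection{Proof of Theorem~\ref{thm:chain}}
Using the symmetry $(I,\theta)\mapsto(-I,-\theta)$, we may assume that $\P$ contains a point above $I_0$. By Lemma~\ref{lem:open} the zone $Z_1$ exists, and we may assume that it tends to a point $I_1\ge I_0$ of $U$.

\emph{We first show that $I_1>I_0$.} Suppose not. Rescale about $I_0$ with $\ell=\max(\lambda,A(q_1^-)-I_0)$, which tends to zero. Let $J_0$ and $J_1$ be the limits of $q_0^+$ and $q_1^-$. Then $|J_0|\le J_s$ and $J_1\ge J_0$. By \eqref{eqn:map}, a periodic orbit with bounded $y$ and rotation number different from $\rho_0$ moves around the circle under $P^l$ in steps of size $O(\ell)$. So every zone other than $Z_0$ in a bounded range of $y$ has gap $O(\ell)$.

We claim that $J_1>J_s$. If $\sigma=0$, then $J_s=0$ and $J_1=1$. If $\sigma\neq0$ and $J_1\le J_s$, then $\ell$ is comparable to $\lambda$, and the limit of $q_1^-$ vanishes at all maxima of $\sigma V$. The singular orbit on $q_1^-$ then enters the neighborhoods in \eqref{eqn:clean}, which is impossible.

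By Lemma~\ref{lem:next}, the zones $Z_2$ and $Z_3$ exist and tend to points $J_2$ and $J_3$ with $J_1<J_2<J_3$. The corresponding limit curves \eqref{eqn:pend} are disjoint. So $Z_2$ has $d\ge d_1\ell$ for some $d_1>0$ independent of $\epsilon$, while its gap is $O(\ell)$. Case (a) of Proposition~\ref{prop:sweep} applies, and the height is $o(\lambda)$ by \eqref{eqn:height}. Finally, $r\to(\E'(J_2)-\E'(J_1))/\E'(J_1)<\infty$. This contradicts Proposition~\ref{prop:key}.

\emph{We next construct the chain.} Apply Lemma~\ref{lem:next} repeatedly in the original variables, upward and downward, starting from $Z_0$ and $Z_1$. The zones converge one by one to the terms of the chain determined by $I_0$ and $I_1$, and no other zone remains in a compact subset of $U$. By Lemma~\ref{lem:open}, this chain contains $\P$.

\emph{Finally, suppose that $I_2$ exists and $I_2\notin\P$.} Case (b) of Proposition~\ref{prop:sweep} applies to $Z_2$, and $r$ is bounded. It remains to show that $Z_2$ has height $o(\lambda)$.

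If $\omega(I_2)$ is irrational, the periodic orbits of $Z_2$ follow an irrational rotation for arbitrarily long times, so $g\to0$. If $\omega(I_2)$ is rational and $\rho_2\neq\omega(I_2)$, then $g\to0$ by the small-step argument above. In both cases \eqref{eqn:height} applies. If $\rho_2=\omega(I_2)$, rescale about $I_2$ with $\ell=\lambda$. Since $V_{I_2}$ is constant, the limits of $q_2^\pm$ are constants by \eqref{eqn:pend}. They are equal because the graphs touch, so again the height is $o(\lambda)$.

This contradicts Proposition~\ref{prop:key}. Hence $I_2\in\P$, and the same argument applies to $I_{-2}$. \qed

\section{Periodically Forced Duffing Oscillator}

We apply Theorem~\ref{thm:chain} to the undamped Duffing oscillator
\begin{equation}
\ddot x+ax+x^3=\epsilon\beta\cos\nu t,\qquad a\in\{-1,0,1\},\quad\beta,\nu>0.
\label{eqn:duf}
\end{equation}
In the region of positive unperturbed energy, the orbit with amplitude $X$ has period
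\[
4\int_0^{\pi/2}\frac{\d\varphi}{\sqrt{a+X^2(1+\sin^2\varphi)/2}} .
\]
So its frequency $\Omega$ has a positive derivative with respect to the action. It ranges over $(1,\infty)$ for $a=1$, and over $(0,\infty)$ otherwise. After rescaling time, \eqref{eqn:duf} has the form \eqref{eqn:sys} with $\omega=\Omega/\nu$ on a half-line $U$, and (A1) holds.

The subharmonic Melnikov functions are given in Section~4 of \cite{Y21}. They are nonzero multiples of $\sin\phi$ when $\Omega=\nu/l$ with $l$ odd, and vanish at all other resonances. Hence every point of $\P$ satisfies (A2).

\begin{prop}
Let $a\in\{-1,0\}$, or let $a=1$ and $\nu>3$. For every sufficiently small $\epsilon\neq0$, the system \eqref{eqn:duf} has no nonexceptional first integral in the region of positive unperturbed energy.
\end{prop}

\begin{proof}
Let $I_0$ be the action with $\Omega=\nu$. It is the largest point of $\P$, and it is not the only one. Since $H_0$ is superlinear, every chain continues indefinitely to the right. So $I_2$ would exist and lie outside $\P$, contrary to Theorem~\ref{thm:chain}.
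\end{proof}

\begin{rmk}
Here $\P$ has no accumulation point in $U$. As observed in \cite{Y21} for $a=0,1$, the real-analytic criterion of \cite{MY21} does not apply. The results of \cite{Y21} allow damping and are local near one complexified orbit, but require meromorphic dependence on $\epsilon$.
\end{rmk}

\section{Additional Examples}

\subsection{A particle in a periodic potential}
Let $H_0=I^2/2$ and $H_1=1/(3-\cos\theta-\cos t)$. All Fourier coefficients of $H_1$ are positive, so $\P=\mathbb{Q}\cap U$. The potential $V_0=((3-\cos\phi)^2-1)^{-1/2}$ has nondegenerate extrema. Theorem~\ref{thm:main} therefore applies on every interval $U$ containing $0$.

For the two-wave potential $H_1=\cos\theta+\beta\cos(\theta-t)$ with $\beta\neq0$, we have $\P=\{0,1\}$. Let $U\supset[-2,1]$ and $I_0=0$. Any chain containing $\P$ has a negative term $I_{-2}$, which is not in $\P$. So Theorem~\ref{thm:chain} gives the same conclusion.

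Chains do occur in integrable families. Reduce the separable Hamiltonian $\frac12(I_1^2+I_2^2)+\epsilon(\cos\theta_1+\cos\theta_2)$ on a positive energy level, with $\theta_1+\theta_2$ as the time. On an arc slightly larger than the first quadrant, $\P$ consists of two points, and they form a chain.

\subsection{Necessity of the twist condition}
For two degrees of freedom, Poincar\'e's theorem assumes only that the Hessian of $\HH_0$ is nondegenerate. In Corollary~\ref{cor:2dof} this is not enough.

\begin{prop}
There is an analytic family $\HH_0+\epsilon\HH_1$ with $\det\mathrm{D}^2\HH_0\neq0$ and a dense Poincar\'e set, on which all potentials are Morse functions, with the following property. For $\epsilon=1/N$, $N\ge2$, it has an analytic first integral which is Morse--Bott on every energy level.
\end{prop}

\begin{proof}
Let $k^{1},k^{2},\ldots$ be the primitive vectors of $\Zset^2$ with positive second component. For $I_2>0$ and $|\epsilon|<1$ put
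\[
\HH=\frac1{I_2}\Bigl(I_1+\epsilon\sum_{i\ge1}v_i(\epsilon)\cos(k^{i}\cdot\theta)\Bigr),\qquad
v_i(\epsilon)=\exp(-i-|k^{i}|^2)\prod_{j=2}^i\Bigl(\epsilon-\frac1j\Bigr).
\]
Then $\det\mathrm{D}^2\HH_0=-I_2^{-4}$. Since $v_i(0)\neq0$, the potential at every resonance is a nonzero multiple of a cosine. For $\epsilon=1/N$ exactly the terms with $i<N$ remain. We have $\dot\theta=(1,-\HH)/I_2$, and differentiation shows that
\[
F=\prod_{i<N}(k_1^{i}-k_2^{i}\HH)\cdot
\Bigl(I_2+\epsilon\sum_{i<N}\frac{k_2^{i}v_i(\epsilon)\cos(k^{i}\cdot\theta)}{k_1^{i}-k_2^{i}\HH}\Bigr)
\]
is conserved. It is analytic, since the product cancels the denominators. On an energy level, with coordinates $(I_2,\theta)$, it either has no critical point or is a nonzero multiple of some $\cos(k^{i}\cdot\theta)$.
\end{proof}

\appendix
\section{A uniform normal form}

We include a proof of the form of the results of \cite{FS90,M56} that was used in Section~5.

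\begin{lem}
\label{lem:moser}
Let $T_\lambda=\mathrm{id}+\lambda X_\lambda$ be real area-preserving maps fixing $0$, where the $X_\lambda$ are holomorphic and uniformly bounded on a fixed neighborhood of $0\in\Cset^2$. Suppose that $\mathrm{D}X_\lambda(0)$ converges, as $\lambda\downarrow0$, to a matrix with negative determinant. Then for small $\lambda$ there are real symplectic coordinates on a neighborhood of fixed size, holomorphic and uniformly bounded together with their inverses, in which
\[
T_\lambda(\xi,\eta)=\bigl(\xi\exp(\lambda b(\xi\eta)),\ \eta\exp(-\lambda b(\xi\eta))\bigr).
\]
For real arguments $b$ lies between two positive constants independent of $\lambda$.
\end{lem}

\begin{proof}
Write $x'=T_\lambda(x)$ as $x'-x=\lambda Y((x+x')/2)$. The field $Y$ is uniformly bounded, and it is Hamiltonian because $T_\lambda$ preserves area. After a bounded linear symplectic change, $Y=(b_0x_1,-b_0x_2)+O(|x|^2)$, with $b_0>0$ bounded away from zero.

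We work with absolutely convergent Fourier series $x(\varphi)=\sum_jx^{(j)}\exp(ij\varphi)$ with values in $\Cset^2$. For $|b/b_0-1|<1/4$, let $L_b$ multiply the $j$th coefficient by $(2/\lambda)\tanh(\lambda bj/2)$. Consider the equation
\[
L_bx=Y(x),\qquad x_1^{(1)}=\xi,\quad x_2^{(-1)}=\eta .
\]
On all modes other than these two, the inverse of $L_b-\mathrm{D}Y(0)$ is uniformly bounded and holomorphic in $b$. The contraction principle therefore solves the corresponding components of the equation, for $(\xi,\eta,b)$ in a polydisk of fixed size.

By invariance under translations of $\varphi$, the two remaining components of $L_bx-Y(x)$ have the form $\xi R_1(\xi\eta,b)$ and $\eta R_2(\xi\eta,b)$. The mean of $(L_bx-Y(x))\wedge\partial_\varphi x$ vanishes, because the multiplier is odd in $j$ and $Y$ is Hamiltonian. Hence $R_2=-R_1$. Since $R_1=(2/\lambda)\tanh(\lambda b/2)-b_0+O(\xi\eta)$, the equation $R_1=0$ determines $b=b(\xi\eta)$ on a disk of fixed size.

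Put $x_\pm=x\pm\lambda Y(x)/2$. Then $x_+=T_\lambda(x_-)$ and $x_+^{(j)}=\exp(\lambda bj)\,x_-^{(j)}$. Replacing $(\xi,\eta)$ by $(s\xi,\eta/s)$ multiplies the $j$th coefficient by $s^j$. So the map $(\xi,\eta)\mapsto x_-(0)$, whose derivative at the origin is $\mathrm{id}+O(\lambda)$, conjugates $T_\lambda$ to the stated form. The density of the area in these coordinates is invariant, hence a function of $\xi\eta$. Multiplying $\xi$ by a suitable function of $\xi\eta$ makes the coordinates symplectic.
\end{proof}

\end{document}
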